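\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.55cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RR}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\UU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\spare}{spare}
\DeclareMathOperator{\leak}{leak}
\def\DEF#1{\textbf{\emph{#1}}}

\title{Minimum-Length Matchings in Geometric Intersection Graphs\\
and Graph Metrics in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected unweighted graph with $m$ edges, and let $T$ be a set
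of vertices of even size. We show that a perfect matching of $T$ that
minimizes the sum of the distances between matched vertices can be found in
$m^{1+o(1)}$ expected time. More generally, we compute a minimum $T$-join for
integer edge lengths in time almost linear in the size of the graph plus the
sum of the absolute lengths. On sparse graphs, including planar ones, earlier
exact algorithms have exponent $3/2$.

The algorithm grows and shrinks moats around the vertices of $T$. We give a
rule for choosing the moats that move, under which the total movement is
near-linear, and we find each move in time almost linear in its size.

We obtain almost-linear time algorithms for minimum-length matchings in
intersection graphs of bounded density, in intersection graphs of unit cubes,
and in dense subsets of the grid. The same holds for the unweighted Chinese
postman problem and for maximum cuts in unweighted planar graphs.
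\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a connected graph, and let $T\subseteq V$ be a set of
\DEF{terminals} of even size. A \DEF{minimum-length matching} of $T$ is a
partition of $T$ into pairs that minimizes the sum of the distances in $G$
between paired terminals. If $G$ is the intersection graph of a family of
sensors, this pairs up the sensors using as few hops as possible. For $T=V$,
the optimum is $|V|/2$ exactly when $G$ has a perfect matching.

A \DEF{$T$-join} is a set $J\subseteq E$ such that $T$ is the set of vertices
of odd degree in $(V,J)$. Finding a minimum-length matching is equivalent to
finding a shortest $T$-join~\cite{EJ73}. This problem contains the Chinese
postman problem~\cite{EJ73}, maximum cuts in planar graphs~\cite{Had75},
ground states of planar spin glasses~\cite{Bar82}, and minimum-weight decoding
of surface codes~\cite{DKLP02}.

\paragraph*{Maximum matchings and minimum-length matchings.}
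Micali and Vazirani~\cite{MV80} find a maximum matching in a graph with $n$
vertices and $m$ edges in $O(m\sqrt n)$ time. For sparse graphs with geometric
structure, nested dissection lowers the exponent from $3/2$ to $\omega/2$,
where $\omega>2$ is an exponent for matrix multiplication. Mucha and
Sankowski~\cite{MS06} showed this for planar graphs, and Bonnet, Cabello, and
Mulzer~\cite{BCM20} for intersection graphs of bounded density and for unit
disk graphs. A recent preprint by OpenAI~\cite{OAI26} gives an $m^{1+o(1)}$
time algorithm for all graphs; see also Li, Li, and Zhang~\cite{LLZ26}.

For minimum-length matchings, the exponent has stayed at $3/2$. The scaling
algorithms of Gabow and Tarjan~\cite{GT91} and of Duan, Pettie, and
Su~\cite{DPS18}, applied to a sparse gadget graph, take $m^{3/2}$ time up to
logarithmic factors. In planar graphs, separators give $O(n^{3/2}\log n)$
time~\cite{LT80,Bar90,SWK90}, and the same approach is used in recent
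worst-case bounds for surface codes~\cite{Baz26}. A maximum-weight matching
with small weights can be found with a few maximum matching
computations~\cite{Pet12}. This does not carry over to our problem. Even when
all edges have length $1$, the primal-dual method may need polynomially many
dual adjustments, and each of them is a maximum matching problem.

\paragraph*{Minimum joins in almost-linear time.}
Let $\ell$ be integer edge lengths of arbitrary sign, and set
\[
  U ~=~ |V|+\sum_{e\in E}\bigl(1+|\ell(e)|\bigr).
\]
We show that a shortest $T$-join can be found in $U^{1+o(1)}$ expected time.
The output is always optimal. The bound is almost linear in the size of the
graph whenever the average absolute length is subpolynomial, and in particular
for unweighted graphs. Table~\ref{tb:results} lists some consequences. The
earlier algorithms mentioned above also handle large lengths, and for those we
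obtain no improvement.

\begin{table}
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{lcl}
problem & expected time & reference\\ \hline\hline
shortest $T$-join, integer lengths & $U^{1+o(1)}$ & Theorem~\ref{thm:main}\\ \hline
minimum-length matching, objects of density $\rho$ in $\RR^2$ & $(\rho n)^{1+o(1)}$ & Theorem~\ref{thm:geo}\\ \hline
minimum-length matching, unit cubes in $\RR^d$ & $n^{1+o(1)}$ & Theorem~\ref{thm:geo}\\ \hline
minimum-length matching, unit disks & $n^{4/3+o(1)}$ & Theorem~\ref{thm:geo}\\ \hline
minimum $L_1$-matching of points in $\{1,\dots,\Delta\}^d$ & $\Delta^{d+o(1)}$ & Corollary~\ref{cor:grid}\\ \hline
maximum cut in a planar graph, weights $\pm1$ & $n^{1+o(1)}$ & Corollary~\ref{cor:cut}\\ \hline
Chinese postman tour, unweighted & $m^{1+o(1)}$ & Corollary~\ref{cor:post}\\ \hline
\end{tabular}
\caption{Running times of our exact algorithms. In intersection graphs,
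distances are measured in hops.}
\label{tb:results}
\end{table}

\paragraph*{Balanced growth.}
We use the classic dual of the problem, a packing of cuts that surround odd
sets of terminals~\cite{Sey81,Seb90}. We call such cuts moats. Growing moats
directly in the graph is also the basis of practical decoders~\cite{HG25}. In
one dual adjustment, some sets acquire a new moat and their neighbors lose
one. Since moats are edge-disjoint, the total work would be linear if moats
were never lost. The difficulty is that a large region may be covered and
uncovered many times.

We prevent this by moving only \emph{balanced} families, in which the volume
of the growing sets can be spread evenly over their unmatched members. A
potential defined on distributions of maximum matchings shows that all such
moves together have size $O(m\log^2 m)$. It remains to find each move without
looking at the whole graph. For this we give a local algorithm that either
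enlarges the matching substantially or competes with every small Tutte--Berge
obstruction.

The local algorithm builds on the maximum matching algorithm of~\cite{OAI26}.
From there we take the decomposition into bins and rows, the fractional
allocation with a logarithmic objective, the contraction of tight sets, and
the idea of removing poorly supplied bins. Our contributions are the balance
rule and its potential, the locality guarantee, and a removal procedure that
needs one allocation instead of a hierarchy of them.

\paragraph*{Organization.}
Section~\ref{sec:basics} fixes the notation and states the two algorithmic
results that we use. In Section~\ref{sec:growth} we derive the main theorem
from the local algorithm, which is presented in Section~\ref{sec:local}.
Section~\ref{sec:apps} contains the applications.

\section{Basics of joins and flows}
\label{sec:basics}

\paragraph*{Notation and computational model.}
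We work on a randomized word-RAM. For $S\subseteq V$, let $\delta(S)$ be the
set of edges with exactly one end in $S$, let $N(S)$ be the set of neighbors
of $S$ outside $S$, and let $\vol(S)=\sum_{v\in S}\deg(v)$. A vertex that is
not covered by a matching is \DEF{exposed}. A graph is \DEF{factor-critical}
if deleting any one vertex leaves a graph with a perfect matching. Such a
graph has an odd number of vertices, and a single vertex is an example. We
write $\log$ for the binary logarithm.

\paragraph*{Joins.}
The following reductions are standard.

\begin{lemma}\label{lem:normal}
In $O(U)$ time, the shortest $T$-join problem reduces to the case of a
connected bipartite graph with $m=O(U)$ edges, all of length $1$, in which
every terminal has degree $1$ and no two terminals are adjacent.
\end{lemma}

\begin{proof}
Let $E^-$ be the set of negative edges and $T^-$ the set of vertices of odd
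degree in $(V,E^-)$. The map $J\mapsto J\triangle E^-$ is a bijection from
$T$-joins to $(T\triangle T^-)$-joins, and
$|\ell|(J\triangle E^-)=\ell(J)-\ell(E^-)$. Hence we may assume $\ell\ge0$.
Contract each component formed by edges of length $0$, make it a terminal if
it contains an odd number of terminals, and delete loops. A join of the
contracted graph extends at no cost along spanning trees of these components.
Next, replace each edge $e$ by a path of $2\ell(e)$ edges, which makes the
graph bipartite. Finally, attach a new leaf to each terminal and let the leaf
be the terminal instead. Every join contains all the new leaf edges.
\end{proof}

In Sections~\ref{sec:growth} and~\ref{sec:local}, the graph $G$ has this form,
and $m$ exceeds a sufficiently large constant. We call the two sides of $G$
its \DEF{colors}.

\paragraph*{Flows and circulations.}
We compute minimum cuts and bipartite matchings with the following result.

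\begin{theorem}[\cite{CKL22,BCK23}]\label{thm:flow}
In a network with $a$ arcs and integer capacities at most $C$, a maximum flow
and a minimum cut can be found deterministically in $a^{1+o(1)}\log(2C)$ time.
\end{theorem}

We also use the fully dynamic minimum-ratio cycle data structure of Chen,
Kyng, Liu, Meierhans, and Probst Gutenberg, with the arc values stored in
dynamic trees. We state the case where the gradient of each arc equals its
length. The implementation of such steps with exact arithmetic and with access
to single values is also described in~\cite{OAI26}. Circulations may be
negative on some arcs.

\begin{theorem}[{\cite[Section 3]{CKL24}}]\label{thm:cycle}
For each $Q$ there are a number $q=Q^{-o(1)}$, $q\le1$, and a deterministic
data structure that performs any adaptive sequence of at most $Q$ of the
following operations in $Q^{1+o(1)}$ total time. It stores an initially empty
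directed multigraph whose arcs have lengths $\lambda_e>0$ and values $f_e$,
with all numbers quasi-polynomially bounded in $Q$.
\begin{itemize}
\item Insert a vertex, insert or delete an arc, or read a value.
\item Perform a \emph{step}. This either adds to $f$ a circulation $h$ with
$\sum_e\lambda_eh_e\ge q^2/100$ and $\sum_e\lambda_e|h_e|\le q/100$, or
certifies that every circulation $h$ satisfies
$\sum_e\lambda_eh_e\le\frac14\sum_e\lambda_e|h_e|$.
\end{itemize}
After a step, it reports a set of arcs, of amortized size $Q^{o(1)}$, that
includes every arc $e$ whose value has changed by more than
$q/(100\lambda_e)$ since it was inserted or last reported.
\end{theorem}

\section{Minimum joins by balanced growth}
\label{sec:growth}

\subsection{Moats and the contact graph}

Two disjoint sets $S,S'\subseteq V$ \DEF{touch} if
$N(S)\cap N(S')\ne\emptyset$. The \DEF{contact graph} of a collection of
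disjoint sets has an edge for every touching pair. A \DEF{moat system} is a
laminar family $\LL$ of subsets of $V$ that contains $\{t\}$ for every
terminal $t$ and has the following properties.
\begin{itemize}
\item[(i)] Every $S\in\LL$ contains an odd number of terminals, and the cuts
$\delta(S)$, $S\in\LL$, are pairwise disjoint.
\item[(ii)] For every $S\in\LL$, all vertices of $N(S)$ have the same color.
We call it the color of $S$.
\item[(iii)] If $S\in\LL$ is not a singleton, then $S$ is the union of the
sets $C\cup N(C)$ over its children $C$ in $\LL$, and the contact graph of the
children is factor-critical.
\end{itemize}
The terminal singletons alone form a moat system.

The maximal sets of $\LL$ are the \DEF{nodes}, and $H$ denotes their contact
graph. The vertices of $G$ that lie in no node are the \DEF{hubs}. An edge of
$G$ between two nodes would lie in two cuts, so $N(S)$ consists of hubs for
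every node $S$. Nodes of different colors are not adjacent in $H$. We will
also use the following consequence of (i) and (iii):
\begin{equation}\label{eq:inner}
\text{if $S$ is not a singleton, each edge of $\delta(S)$ has its end in $S$
in $N(C)$ for a child $C$ of $S$.}
\end{equation}

We never construct $H$. We store each cut as a list, and for each edge of $G$
the set whose cut contains it, if there is one. The nodes at a hub are then
found by going through its edges. For a set $X$ of nodes, let $N(X)$ be the
union of the sets $N(S)$, $S\in X$, and define
\[
  \size(X)~=~\sum_{z\in N(X)}\deg(z),\qquad
  \vol(X)~=~\sum_{S\in X}\vol(S).
\]
If $H[X]$ is factor-critical, a \DEF{witness} for $X$ is data from which a
matching of $H[X]$ that exposes only a prescribed node can be computed in
$\size(X)\,m^{o(1)}$ time. Each non-singleton set of $\LL$ stores a witness
for its children, from the time when they were nodes. Every edge of a contact
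graph that we store comes with a common neighbor of its two sets.

\begin{lemma}\label{lem:optimal}
If $H$ has a perfect matching, then a shortest $T$-join has $|\LL|$ edges.
Given the matching, we can construct such a join by using each witness once
and $O(m)$ additional time.
\end{lemma}

\begin{proof}
Every $T$-join meets every cut $\delta(S)$, $S\in\LL$, so it has at least
$|\LL|$ edges. We select one edge of each cut, from the top down. For two
matched sets, select an edge from each of them to a common neighbor. Suppose
that the edge of a non-singleton set $S$ has been selected, and let $u$ be its
end in $S$. By~\eqref{eq:inner}, there is an edge from $u$ to a child $C$, and
we select it for $C$. The other children are matched in pairs by~(iii).

The selected edges are distinct by~(i). The construction pairs up their ends
at common vertices, except for the terminal end of the edge selected for each
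singleton. Thus they form a $T$-join.
\end{proof}

\subsection{Growth steps}

A \DEF{Tutte family} $\XX$ consists of disjoint sets of nodes, all of one
color, such that each member has an odd number of nodes and $H$ has no edge
between different members. Let $\Gamma(\XX)$ be the set of nodes that lie in
no member and are adjacent to a member. The \DEF{surplus} and the size of
$\XX$ are
\[
  s(\XX)~=~|\XX|-|\Gamma(\XX)|,\qquad
  \size(\XX)~=~\sum_{X\in\XX}\size(X).
\]
Every matching exposes at least $s(\XX)$ nodes in the members of $\XX$.

A matching \DEF{fits} $\XX$ if it has $(|X|-1)/2$ edges inside each member $X$
and matches every node of $\Gamma(\XX)$ to a node of a member. Exactly
$s(\XX)$ members then contain an exposed node. For $B>0$, the family $\XX$ is
\DEF{$B$-balanced} if each member induces a factor-critical graph and there is
a probability distribution on fitting matchings such that
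\begin{equation}\label{eq:balanced}
  \Pr[\text{$X$ contains an exposed node}]~\ge~\frac{\vol(X)+\size(X)}{B}
  \qquad\text{for all $X\in\XX$.}
\end{equation}

For $X\in\XX$, let $\hat X\subseteq V$ be the union of $N(X)$ and the nodes of
$X$. Note that $\vol(\hat X)=\vol(X)+\size(X)$. The \DEF{growth step} for a
$B$-balanced family $\XX$ adds the sets $\hat X$ to $\LL$ and removes the sets
of $\Gamma(\XX)$ from $\LL$. The children of a removed set become nodes.

\begin{lemma}\label{lem:step}
A growth step yields a moat system. Every matching $M$ that fits $\XX$ gives a
matching of the new contact graph whose exposed nodes are the exposed nodes of
$M$ outside the members, together with the sets $\hat X$ for which $X$
contains an exposed node of $M$.
\end{lemma}

\begin{proof}
No singleton is removed. Indeed, a singleton has only one hub, so it is
adjacent to at most one member $X$. If it were in $\Gamma(\XX)$, every fitting
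matching would match it into $X$, contradicting~\eqref{eq:balanced}.

Different members share no hub, so the new family is laminar. Hubs are not
terminals, so $\hat X$ contains an odd number of terminals. Property~(iii)
holds by construction. Every edge of $\delta(\hat X)$ has the form $zu$ with
$z\in N(X)$ and $u\notin\hat X$. All such $z$ have the color of $\XX$, which
gives~(ii). If $u$ was a hub, then $zu$ was in no cut, and $u$ lies in no new
set because it has the other color. Otherwise $u$ was in a node of
$\Gamma(\XX)$. Then $u$ again lies in no new set, and $zu$ was only in the cut
of this node, which has been removed. This gives~(i).

The edges of $M$ between nodes outside the members and $\Gamma(\XX)$ remain
edges of the contact graph. Suppose that $M$ matches $R\in\Gamma(\XX)$ into
$X$ through the hub $z$, and let $zu\in\delta(R)$. By~\eqref{eq:inner}, we
have $u\in N(C)$ for a child $C$ of $R$, and also $u\in N(\hat X)$. We match
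$\hat X$ to $C$ and the other children of $R$ in pairs.
\end{proof}

Given witnesses for the members, creating $\hat X$ takes $O(\size(X))$ time.
Removing it in a later step takes $\size(X)\,m^{o(1)}$ time, which we charge
to its creation. Thus a growth step has amortized cost
$\size(\XX)\,m^{o(1)}$.

\subsection{The total amount of growth}

The \DEF{deficiency} of $H$ is the number of nodes exposed by a maximum
matching. The next lemma is the reason for the balance condition.

\begin{lemma}\label{lem:total}
Consider a sequence of growth steps for $B$-balanced families
$\XX_1,\XX_2,\dots$, starting with a contact graph of deficiency $\kappa_0$.
Then $\sum_i\size(\XX_i)\le 2m+B\kappa_0$.
\end{lemma}

\begin{proof}
Define
\[
  \Psi~=~\max\ \sum_{\text{nodes }S}
  \min\bigl\{\vol(S),\,B\cdot\Pr[\text{$S$ is exposed}]\bigr\},
\]
where the maximum is over all probability distributions on the maximum
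matchings of $H$. The nodes are disjoint, so $0\le\Psi\le2m$. Consider one
step, for a family $\XX$. Let $\Psi,\kappa$ and $\Psi',\kappa'$ be the
potential and the deficiency before and after it. It suffices to show that
\begin{equation}\label{eq:psi}
  \Psi'~\ge~\Psi+\size(\XX)-B(\kappa-\kappa').
\end{equation}

Let $W$ be the set of nodes outside the members and $\Gamma(\XX)$. Let $M$ be
a maximum matching of $H$. Suppose that it exposes $e_W$ nodes of $W$ and
$e_\Gamma$ nodes of $\Gamma(\XX)$, and that it has $a$ edges between these two
sets. At most $|\Gamma(\XX)|-a-e_\Gamma$ of its edges enter the members, so it
exposes at least $s(\XX)+a+e_\Gamma$ nodes in the members. Hence
\[
  \kappa~\ge~e_W+a+s(\XX)+2e_\Gamma.
\]
Keep the edges of $M$ inside $W$, and replace the others by the edges outside
$W$ of any fitting matching. The result fits $\XX$ and exposes exactly
$e_W+a+s(\XX)$ nodes. Therefore it is a maximum matching, and $e_\Gamma=0$.
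It still exposes every node of $W$ that $M$ exposes.

Now draw $M$ from a distribution that attains $\Psi$, draw the fitting
matching from the distribution in~\eqref{eq:balanced}, combine them as above,
and apply Lemma~\ref{lem:step}. We obtain a random matching of the new contact
graph with $\kappa$ exposed nodes. In particular, $\kappa'\le\kappa$. Evaluate
the sum in the definition of $\Psi$ for this random matching. The terms of the
nodes in $W$ have not decreased. The nodes of $\Gamma(\XX)$ contributed $0$ to
$\Psi$, since they were never exposed. The nodes of a member $X$ contributed
at most $\vol(X)$, whereas $\hat X$ contributes $\vol(X)+\size(X)$
by~\eqref{eq:balanced}. So the sum is at least $\Psi+\size(\XX)$.

Finally, enlarge the random matching to a maximum matching along augmenting
paths. This covers exactly $\kappa-\kappa'$ exposed nodes, so the sum drops by
at most $B(\kappa-\kappa')$. This proves~\eqref{eq:psi}.
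\end{proof}

\subsection{The algorithm}

Set
\[
  \eta=\frac1{20\log m},\qquad \gamma=2^{-50\lceil\sqrt{\log m}\,\rceil}.
\]
Then $1/\gamma=m^{o(1)}$ and $\sqrt\gamma=o(\eta)$. In Section~\ref{sec:local}
we prove the following.

\begin{proposition}\label{prop:local}
Suppose we are given a moat system, a matching $M$ of $H$, a color, the list
of the $k\ge1$ exposed nodes of this color, and integers
$2\le L\le B\le m^2$. In $kL\,m^{o(1)}$ expected time we can do one of the
following.
\begin{itemize}
\item[(a)] Change $M$ into a matching with at least $\gamma k$ more edges.
\item[(b)] Find a $B$-balanced family $\XX$ of the given color, with witnesses
for its members, and change $M$ into a matching that fits $\XX$ and is no
smaller. The family satisfies
\begin{align}
 s(\XX)&~\ge~k-\eta k-1000\,m/L,\label{eq:all}\\
 s(\XX)&~\ge~s(\YY)-\eta k-400\size(\YY)/L-200\,m/B\label{eq:compete}
\end{align}
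for every Tutte family $\YY$ of that color.
\end{itemize}
\end{proposition}

We start with the terminal singletons and the empty matching, and we work in
\DEF{phases} until the matching is perfect. A phase that starts with $k_0$
exposed nodes ends when at most $k_0/2$ remain. Throughout the phase, $B$ is
the least power of two that is at least $4000\,m/(\eta k_0)$.

A phase consists of \DEF{rounds}. In a round we choose a color that has at
least half of the exposed nodes, say $k$ of them. Then $k\ge k_0/4$ and
$1000\,m/B\le\eta k$. For $i=1,2,\dots,\log B$, we apply
Proposition~\ref{prop:local} with $L=2^i$. In case~(a), we keep the larger
matching and end the round. In case~(b), we test whether
\begin{equation}\label{eq:accept}
  s(\XX)~\ge~\bigl(\tfrac12+3i\eta\bigr)k.
\end{equation}
If so, we perform the growth step for $\XX$, update the matching by
Lemma~\ref{lem:step}, and end the round. If not, we undo the changes to $M$
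and go to the next $i$.

\begin{lemma}\label{lem:round}
Every round ends in one of these two ways. If it ends with a growth step for
$\XX$ and parameter $L$, then $kL=O(\size(\XX)\log m)$.
\end{lemma}

\begin{proof}
For $L=B$, inequality~\eqref{eq:all} gives $s(\XX)\ge(1-2\eta)k$. Since
$i\le2\log m$, the right side of~\eqref{eq:accept} is at most $0.8k$, so the
test succeeds.

Suppose that $\XX$ is accepted at index $i$. If $i=1$, then
$kL=2k\le4s(\XX)\le4\size(\XX)$. Otherwise, let $\XX'$ be the family rejected
at index $i-1$. We apply~\eqref{eq:compete} to that call, with $\YY=\XX$:
\[
 \bigl(\tfrac12+3(i-1)\eta\bigr)k~>~s(\XX')
 ~\ge~\bigl(\tfrac12+3i\eta\bigr)k-2\eta k-800\size(\XX)/L.
\]
Hence $kL\le800\size(\XX)/\eta$.
\end{proof}

We can now add up the costs of a phase. A round that ends in case~(a) takes
$kB\,m^{o(1)}=m^{1+o(1)}$ expected time. It covers at least $\gamma k_0/2$
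more nodes, so there are $O(1/\gamma)$ such rounds. By Lemma~\ref{lem:round},
the calls in any other round, and its growth step, are paid for by
$\size(\XX)\,m^{o(1)}$. By Lemma~\ref{lem:total}, these sizes sum to at most
$2m+Bk_0=O(m\log m)$. There are $O(\log m)$ phases. The final application of
Lemma~\ref{lem:optimal} is charged to the creation of the sets of $\LL$.
Together with Lemma~\ref{lem:normal}, this gives our main result.

\begin{theorem}\label{thm:main}
Let $G=(V,E)$ be a connected graph with integer edge lengths $\ell$, let
$T\subseteq V$ have even size, and let $U=|V|+\sum_{e\in E}(1+|\ell(e)|)$.
A shortest $T$-join can be found by a Las Vegas algorithm in $U^{1+o(1)}$
expected time.
\end{theorem}

\section{Finding a balanced family locally}
\label{sec:local}

We now prove Proposition~\ref{prop:local}. The moat system is fixed, and we
consider only the nodes of the given color. Set
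\[
  \beta=\gamma^{-2},\qquad \eps=\gamma^2/m.
\]

The idea is to give each exposed node $L$ units of spare capacity and to let
the capacity spread along alternating paths. The search advances only where a
constant amount of capacity is available for each operation performed there.
This limits it to about $kL$ operations. On the other hand, a small Tutte
family of large surplus necessarily holds a lot of capacity, so the search can
be completed on most of it.

\subsection{Bins and rows}

We partition the nodes into \DEF{bins}, \DEF{rows}, and \DEF{outside nodes}.
A bin is a set of nodes that induces a factor-critical graph, and a row is a
single node. The outside nodes carry a matching among themselves, and the ones
that it exposes are called \DEF{discarded}.

We maintain a network with a vertex for each bin, a vertex for each row, and
an apex. A \DEF{link} is an arc from a row to a bin, and it represents an edge
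of $H$ between them. A \DEF{spare arc} goes from the apex to a bin. Parallel
arcs are allowed, and every arc has a positive value. Each row has at least
one link and a nonnegative \DEF{debt}. The \DEF{weight} $w(d)$ of a bin $d$ is
its number of spare arcs. We keep the following invariants.
\begin{itemize}
\item The values of the arcs entering a bin sum to $L$.
\item The values of the links of a row and its debt sum to $L$.
\item We have $w(d)\ge1$, and at most $w(d)$ links enter $d$.
\end{itemize}
We also keep an \DEF{assignment}, which is a matching of rows to bins along
links. The state is \DEF{clean} if there is no debt, every spare arc has value
at least $\gamma/2$, and every row is assigned. Since bins are
factor-critical, a clean state represents a matching of $H$ that exposes the
discarded nodes and one freely chosen node of each unassigned bin.

Initially, each of the $k$ exposed nodes is a bin with one spare arc of value
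$L$. All other nodes are outside and matched as in $M$. We do not look at them
until the search reaches them.

For a set $Y$ of bins, let $w(Y)$ be its total weight, $\spare(Y)$ the total
value of its spare arcs, and $A(Y)$ the set of rows all of whose links end in
$Y$. In a clean state, every nonempty $Y$ satisfies
\begin{equation}\label{eq:hall}
  L\bigl(|Y|-|A(Y)|\bigr)~\ge~\spare(Y)~\ge~\gamma\,w(Y)/2~>~0.
\end{equation}
Thus every nonempty set $Z$ of rows has links to at least $|Z|+1$ bins. We
call $Y$ \DEF{tight} if $|Y|-|A(Y)|=1$.

The next lemma deals with two adjacent bins. Its depth-first search is that of
Chechik et al.~\cite{CHI17}.

\begin{lemma}\label{lem:collide}
Suppose the state is clean and we are given an edge of $H$ between distinct
bins $d_1$ and $d_2$. We can do one of the following.
\begin{itemize}
\item[(a)] Find a tight set $Y\supseteq\{d_1,d_2\}$ whose bins, together with
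$A(Y)$, induce a factor-critical graph. The time is linear in the number of
links of $A(Y)$.
\item[(b)] Determine in $O(L/\gamma)$ time that all rows can be matched along
links to bins other than $d_1$ and $d_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the following implicit digraph. A source has two parallel arcs to
each of $d_1$ and $d_2$. Each link gives two parallel arcs from its row to its
bin. Each bin has one arc, which goes to its assigned row, or to a sink if the
bin is unassigned. By~\eqref{eq:hall}, every vertex set that contains the
source but not the sink has a leaving arc. Call it \emph{narrow} if it has
exactly one. The bins of a narrow set form a tight set that contains $d_1$ and
$d_2$. Conversely, such a tight set $Y$ forms a narrow set with $A(Y)$ and the
source. By submodularity, the intersection of two narrow sets is narrow.

If there is no narrow set, then any set $Z$ of rows with links to both $d_1$
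and $d_2$ has links to at least $|Z|+2$ bins, and (b) holds by Hall's theorem.
Otherwise, let $S$ be the least narrow set. It consists of the source, the
least tight set $Y\supseteq\{d_1,d_2\}$, and $A(Y)$. We check
factor-criticality. To expose a node of a bin $d\in Y$, match $A(Y)$ to
$Y\setminus\{d\}$, which is possible by~\eqref{eq:hall}. To expose a row $r$,
use the given edge and match $A(Y)\setminus\{r\}$ to
$Y\setminus\{d_1,d_2\}$. If a set $Z\subseteq A(Y)\setminus\{r\}$ violated
Hall's condition, its bins would form a tight set $Y'\subseteq Y$ with
$d_1,d_2\in Y'$ and $A(Y')=Z$. Then $Y'=Y$ by minimality, which contradicts
$r\notin Z$. In both cases the matching extends into the bins.

It remains to find $S$. For $D=1,2,4,\dots$, run a depth-first search from the
source until it reaches the sink or has examined $2D+1$ arcs. In the first
case, let $v$ be the sink. In the second case, the vertices in whose subtree
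more than $D$ arcs were examined form a path, and we let $v$ be the deepest
one. Reverse the tree path to $v$ temporarily, and search from the source
again, giving up at the sink or after more than $D$ arcs.

Suppose that at most $D$ arcs have their tail in $S$. We claim that
$v\notin S$. This is clear if $v$ is the sink. Otherwise, more than $D$
examined arcs have their tail outside $S$. All these tails are in the subtree
of the head $y$ of the arc leaving $S$, so $v$ is in this subtree. A vertex of
$S$ below $y$ has only vertices of $S$ below it, so it cannot be $v$. This
proves the claim. Consequently, no arc leaves $S$ after the reversal, and the
second search finishes.

Conversely, suppose that the second search finishes, and let $R$ be the set
that it reaches. Reversing the path lowers the number of arcs leaving $R$ by
one if $v\notin R$, and does not change it otherwise. Hence $R$ is narrow and
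$v\notin R$. Then $S\subseteq R$ and $v\notin S$, so $R=S$.

The number of arcs with tail in $S$ is linear in the number of links of
$A(Y)$. By~\eqref{eq:hall}, the latter is at most $w(Y)\le2L/\gamma$. So we
can stop doubling at $D=O(L/\gamma)$, and both time bounds follow.
\end{proof}

In case~(a), we \DEF{merge} $Y$ and $A(Y)$ into one bin. The links of $A(Y)$
are deleted, and all other arcs into $Y$ now enter the new bin. Their values
sum to $L|Y|-L|A(Y)|=L$. At most one remaining row was assigned to a bin of
$Y$, so the state stays clean. We record the deleted links and the given edge.
By the proof above, these records form a witness: they are unfolded from the
top down, with one bipartite matching computation per merge.

To repair the assignment we use random walks, in the spirit of Goel, Kapralov,
and Khanna~\cite{GKK13}.

\begin{lemma}\label{lem:walk}
Suppose the state is clean, except that some rows are unassigned. We can
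assign one more row using a random walk of expected length
$O((L/\gamma)\log m)$.
\end{lemma}

\begin{proof}
Start at an unassigned row. At a row, follow a link of value $x$ with
probability $x/L$. At a bin, stop if it is unassigned, and otherwise go to its
row. Let $p_t$ be the maximum, over all bins $d$, of the probability that the
$t$-th bin visited is $d$. The assignment is injective, and the links into any
bin have total value at most $L-\gamma/2$. Thus
$p_t\le(1-\gamma/(2L))^t$ by induction. There are at most $m$ bins, so the
bound on the length follows. Erasing the loops of the walk gives an augmenting
path.
\end{proof}

\subsection{Prices}

Let $\varphi(f)=\ln f-\eps/f$. We have $\varphi'(f)\ge1/f$ for all $f>0$, and
$\varphi'(f)\le2/f$ for $f\ge\eps$. The second term of $\varphi$ only serves
to keep the values polynomially bounded away from $0$. The potential of the
network is
\[
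  \Phi~=~\sum_{\text{spare arcs }e}\beta\bigl(\varphi(f_e)+4\bigr)
  +\sum_{\text{links }e}\bigl(\varphi(f_e)-\ln L\bigr).
\]

We store the network in the data structure of Theorem~\ref{thm:cycle}. Each
arc has a \DEF{cached value} $\hat f_e$, its value when it was last inserted.
Its length is $\beta\varphi'(\hat f_e)$ for a spare arc and
$\varphi'(\hat f_e)$ for a link. We delete and reinsert an arc whenever it is
reported or we change its value ourselves. Since $\lambda_e\ge1/\hat f_e$, we
have $|f_e-\hat f_e|\le q\hat f_e/100$ between steps.

To \DEF{settle} the network, we perform steps until we get a certificate.
Circulations preserve the invariants and the total spare value. Along a
successful step, $f_e$ stays within a factor $1\pm q/50$ of $\hat f_e$, so
$\partial\Phi/\partial f_e$ stays within a factor $1\pm q/20$ of $\lambda_e$.
Hence the step increases $\Phi$ by at least $q^2/200$.

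The certificate says that there is no negative cycle if each arc costs
$-\frac34\lambda_e$ forward and $\frac54\lambda_e$ backward. So there are
\DEF{prices} $\psi$ on the vertices, with price $0$ at the apex, that increase
along each arc by an amount in $[\frac34\lambda_e,\frac54\lambda_e]$. Thus, in
a settled network, a spare arc of value $f$ into $d$ and a link of value $x$
from $r$ to $d$ satisfy
\begin{align}
  \psi_d&\ge\frac{\beta}{2f}, & \psi_d&\le\frac{3\beta}{f}
  \quad\text{if $f\ge\eps$},\label{eq:price1}\\
  \psi_d-\psi_r&>0, & \psi_d-\psi_r&\le\frac3x
  \quad\text{if $x\ge\eps$}.\label{eq:price2}
\end{align}
The prices are used only in the analysis.

For a set $Y$ of bins, let $\leak(Y)$ be the total value of the links that
enter $Y$ from rows not in $A(Y)$. Write $Y_\theta$ for the set of bins of
price greater than $\theta$.

\begin{lemma}\label{lem:sweep}
In a settled network, for any $0<a<b$ there is $\theta\in(a,b)$ with
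\[
  \leak(Y_\theta)~\le~\Bigl(\frac3{b-a}+\eps\Bigr)w(Y_a).
\]
\end{lemma}

\begin{proof}
Choose $\theta$ uniformly in $(a,b)$. A link from $r$ to $d$ counts only if
$\psi_d>\theta$ and $r$ has a link to a bin of price at most $\theta$.
By~\eqref{eq:price2}, this implies $\psi_r<\theta<\psi_d$. So a link of value
at least $\eps$ contributes at most $3/(b-a)$ in expectation, and any other
link contributes at most $\eps$. Only links into $Y_a$ can count, and there
are at most $w(Y_a)$ of them.
\end{proof}

\begin{lemma}\label{lem:peel}
Suppose the network is settled, its total weight is at most $m^4$, and some
spare arc has cached value less than $\gamma$. We can find a nonempty set $Y$
of bins, in $w(Y)\,m^{o(1)}$ time, such that $\leak(Y)\le\gamma\,w(Y)$ and
every spare arc of $Y$ has value at most $7\sqrt\gamma$.
\end{lemma}

\begin{proof}
Let $\gamma_i=24^i\gamma$, and let $Z_i$ be the set of bins that have a spare
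arc of cached value less than $\gamma_i$. Let $K=2^{\sqrt{\log m}}$, and take
the first $i\ge0$ with $w(Z_{i+1})\le Kw(Z_i)$. Then $i\le4\sqrt{\log m}$, so
$\gamma_{i+1}\le\sqrt\gamma$. We find these sets by keeping the spare arcs
sorted by cached value.

Set $a=\beta/(6\gamma_i)$ and $b=2a$. By~\eqref{eq:price1}, the bins of $Z_i$
have price greater than $b$, and the bins outside $Z_{i+1}$ have price less
than $a$. Lemma~\ref{lem:sweep} gives a set $Y$ with
$Z_i\subseteq Y\subseteq Z_{i+1}$ and
\[
  \leak(Y)~\le~(18\gamma_i/\beta+\eps)\,Kw(Z_i)~\le~\gamma\,w(Z_i).
\]
A bin of $Z_{i+1}$ has price at least $\beta/(2.2\gamma_{i+1})$.
By~\eqref{eq:price1} again, all its spare arcs have value at most
$7\gamma_{i+1}\le7\sqrt\gamma$.

To compute a suitable set, we minimize $\leak(Y)$ subject to
$Z_i\subseteq Y\subseteq Z_{i+1}$. This is a minimum cut problem on the bins
of $Z_{i+1}$ and the rows linked to them. Each link has its value as capacity,
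and infinite capacity in the reverse direction. The bins of $Z_i$ are forced
to the sink side. The rows that also have a link to a bin outside $Z_{i+1}$
are forced to the source side; we recognize them by counting links. The
instance has size $O(Kw(Z_i))$, and Theorem~\ref{thm:flow} applies.
\end{proof}

\subsection{The search}

\paragraph*{Tasks.}
Each bin has a list of \DEF{tasks}. When a node $S$ first becomes part of a
bin, or does so again after having been outside, it brings one \emph{claim
task} for each edge of $\delta(S)$ and $\lceil\vol(S)L/B\rceil$ \emph{idle
tasks}. A hub can be \DEF{owned} by one bin. When it becomes owned, it brings
one \emph{scan task} for each of its edges. A merged bin inherits the tasks
and the hubs of its parts. Tasks are represented by counters and pointers, so
they cost nothing before they are executed.

As long as some bin $d$ has both a task and a spare arc $e$ of cached value at
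least $4$, we execute one task of $d$. First, we move one unit of value from
$e$ to a new spare arc into $d$. An idle task does nothing else.

A claim task looks at the hub $z$ at the end of its edge. If $z$ is not owned,
then $d$ now owns it. If another bin owns $z$, then the two bins
\DEF{collide}.

A scan task looks at the node $S$ whose cut contains its edge. If there is no
such node, or if $S$ is in $d$, it does nothing else. Otherwise $S$ is adjacent
to $d$ in $H$, and there are four cases.
\begin{enumerate}
\item $S$ is outside and matched to $S'$. Then $S$ becomes a row, assigned to
the new bin $\{S'\}$. The new bin gets a link from $S$ of value $L-1$ and a
spare arc of value $1$. We add a link from $S$ to $d$ of value $1$ and
subtract $1$ from $e$.
\item $S$ is a row. Take its link of largest cached value, say to $d'$. We
move $\eps$ from this link to a new link from $S$ to $d$, and we move $\eps$
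from $e$ to a spare arc of $d'$. A row has at most $m+1$ links, so the chosen
link had value at least $2\eps$.
\item $S$ is in another bin. Then the two bins collide.
\item $S$ is discarded. Then we have a \DEF{gain} with $I=\{d\}$.
\end{enumerate}
When two bins collide, we apply Lemma~\ref{lem:collide}. In case~(a) we merge.
In case~(b) we have a gain, and $I$ consists of the two bins. For both kinds
of gain, we have an edge of $H$ to be added to the matching, and all rows can
be matched to bins not in $I$. If the task causes no gain, we set
$I=\emptyset$.

The value of $e$ stays at least $1$, so a task keeps the state clean. After
every task we run the following procedure.

\paragraph*{Repair.}
To \DEF{delete} a set of bins, we remove them with their arcs, add the value
of each removed link to the debt of its row, and remove the rows that have no
link left. We first delete $I$. Then we repeatedly settle the network and do
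the first of the following that applies.
\begin{enumerate}
\item If a spare arc has cached value less than $\gamma$, delete the set $Y$
of Lemma~\ref{lem:peel}. We say that $Y$ is \DEF{peeled}. This creates total
debt $\leak(Y)$ on the remaining rows.
\item If a row has debt $p>0$, take one of its links, say to $d'$. Reduce the
debt and a spare arc of $d'$ by $\min\{p,\gamma/2\}$, and increase the link by
the same amount. We call this a \DEF{payment}.
\item Otherwise, leave the loop.
\end{enumerate}
The total spare value starts at $kL$ and never increases. So the total weight
is at most $2kL/\gamma\le m^4$ when the repair starts, and it can only
decrease during the repair, as Lemma~\ref{lem:peel} requires.

Let $Y^*$ be the set of all bins deleted in this repair. The removed rows form
the set $A(Y^*)$ of the network before the repair. They can therefore be
matched into $Y^*\setminus I$, and we compute such a matching. We add the edge
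of the gain, if any, and extend the matching into the bins of $Y^*$ using
their witnesses. All these nodes become outside nodes. Their tasks are
dropped, and the hubs owned by $Y^*$ are released. Exactly
$|Y^*\setminus I|-|A(Y^*)|$ of the nodes stay exposed and are discarded.

At most $|Y^*|-|A(Y^*)|$ remaining rows were assigned to $Y^*$. We reassign
them by Lemma~\ref{lem:walk}. To choose a link in the walk, we sample it by
cached value and accept it with probability $f_e/(2\hat f_e)$. The state is
now clean and settled.

\paragraph*{Output.}
A gain adds one edge to the represented matching, and nothing else changes its
size. As soon as there have been at least $\gamma k$ gains, we finish the
current repair and output this matching. This is case~(a) of
Proposition~\ref{prop:local}.

Otherwise, the search stops when no task can be executed. Call a bin
\DEF{finished} if it has no task left. A finished bin $d$ owns all hubs of
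$N(d)$, and every node outside $d$ at these hubs is a row with a link to $d$.
Here we use that a row with a link to $d$ remains a row until $d$ is deleted
or merged with it. Thus any set $\XX$ of finished bins is a Tutte family, and
$\Gamma(\XX)$ is the set of rows linked to it. We choose such a set that
maximizes
\[
  F(\XX)~=~L\cdot s(\XX)-w(\XX).
\]
This is a maximum closure problem, solved by one minimum cut computation. We
show below that $\XX$ is $B$-balanced, so $\Gamma(\XX)$ can be matched into
$\XX$. We reassign these rows accordingly and keep the assignment of the
others. We output $\XX$ and the represented matching, which fits $\XX$.

\subsection{Analysis}

\begin{lemma}\label{lem:time}
The search takes $kL\,m^{o(1)}$ expected time. If it ends with fewer than
$\gamma k$ gains, then it executes $O(kL)$ tasks and discards
$O(\sqrt\gamma\,k)$ nodes.
\end{lemma}

\begin{proof}
Initially $\Phi\ge0$. The term of every link is negative, and
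$\varphi(f)+4\le21f$ for all $f>0$. As the total spare value is at most $kL$,
the positive terms of $\Phi$ sum to at most $21\beta kL$. We go through the
changes of $\Phi$.
\begin{itemize}
\item A task creates one or two spare arcs of value $1$, each adding
$\beta(4-\eps)$. The arc $e$ goes from a value of at least $3$ down by at most
$2$, which costs at most $\beta(\ln3+\eps)$. The changes to links cost
$O(\log m)$. In total, $\Phi$ increases by at least $\beta$.
\item A successful step increases $\Phi$ by at least $q^2/200$. Merging bins
and removing links do not decrease $\Phi$.
\item During a payment, the spare arc keeps a value of at least $0.4\gamma$.
So payments cost at most $3\beta/\gamma$ per unit of debt. We charge this to
the deletion that created the debt.
\item Peeling $Y$ removes $w(Y)$ spare arcs of value at most $7\sqrt\gamma$,
which increases $\Phi$ by at least $6\beta w(Y)$. It creates debt at most
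$\gamma w(Y)$. The net increase is at least $3\beta w(Y)$.
\item Deleting $I$ in a gain removes spare value at most $2L$ and creates debt
at most $2L$. This costs $O(\beta L/\gamma)$.
\end{itemize}
Let $g\le\gamma k+1$ be the number of gains so far, and let $P$ be the total
weight peeled. It follows that both $P$ and the number of tasks are
$O(kL+gL/\gamma)$, and that the number of successful steps is at most
$O(\beta/q^2)$ times this bound. Moreover, $\Phi\ge-m^{O(1)}$ at all times, so
the term $-\eps/f$ keeps all values above $m^{-O(1)}$.

Each task creates $O(1)$ arcs. A payment either pays $\gamma/2$ or clears a
debt, so there are at most $2P+4gL/\gamma$ payments, plus one per removed
link. The network is settled once per task, peel, and payment. In a merge, we
keep the vertex of the heaviest bin and move the arcs of the other bins to it,
so each arc moves $O(\log m)$ times. Case~(a) of Lemma~\ref{lem:collide} is
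charged to the links that it deletes, and case~(b) to a gain. The matching
computations are charged to the deleted bins and to their records.

The number of bins minus the number of rows starts at $k$. Creating a row with
its bin and merging do not change it, and a repair lowers it by
$|Y^*|-|A(Y^*)|$. Hence there are at most $k$ random walks.

Altogether, we may use Theorem~\ref{thm:cycle} with $Q=kL\,m^{o(1)}$. If the
walks exceed twice our bound on their expected total length, we undo the
search and restart it. We take $Q\ge1/\gamma$, so that numbers polynomial in
$m$ are quasi-polynomial in $Q$. This proves the time bound.

Now suppose that $g<\gamma k$, so that $P=O(kL)$. In a clean state, the total
spare value is $L$ times the number of bins minus the number of rows. A repair
that discards $c$ nodes therefore lowers the total spare value by exactly
$L(|I|+c)$. Deleting $I$ and paying the resulting debts accounts for at most
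$L|I|$. Peeling $Y$ and paying the resulting debts accounts for at most
$(7\sqrt\gamma+\gamma)w(Y)$. Hence at most
$8\sqrt\gamma\,P/L=O(\sqrt\gamma\,k)$ nodes are ever discarded.
\end{proof}

For the next two lemmas, suppose that the search ends with fewer than
$\gamma k$ gains, and let $\XX$ be its output.

\begin{lemma}\label{lem:balanced}
The family $\XX$ is $B$-balanced, and the records of its members are
witnesses.
\end{lemma}

\begin{proof}
Let $Y\subseteq\XX$, and let $Z$ be the set of rows of $\Gamma(\XX)$ that have
no link to $\XX\setminus Y$. Since $F(\XX)\ge F(\XX\setminus Y)$, we have
\[
  L|Z|~\le~\sum_{d\in Y}\bigl(L-w(d)\bigr).
\]
By the max-flow min-cut theorem, each row of $\Gamma(\XX)$ can distribute one
unit along its links into $\XX$ so that each $d\in\XX$ receives at most
$1-w(d)/L$. The bipartite matching polytope is integral. So there is a random
matching of $\Gamma(\XX)$ into $\XX$ that misses each $d$ with probability at
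least $w(d)/L$. It extends to a fitting matching.

Every executed task has added a spare arc. A finished bin $d$ has executed
$\size(d)$ scan tasks and at least $\vol(d)L/B$ idle tasks. As $L\le B$, we
get
\[
  \frac{w(d)}L~\ge~\frac{\size(d)}L+\frac{\vol(d)}B
  ~\ge~\frac{\size(d)+\vol(d)}B.
\]
Finally, each link in the records of $d$ comes from one of its scan tasks or
was created together with one of its nodes. So the records have total size
$O(\size(d))$.
\end{proof}

\begin{lemma}\label{lem:compete}
The family $\XX$ satisfies~\eqref{eq:all} and~\eqref{eq:compete}.
\end{lemma}

\begin{proof}
The final network is clean and settled, and its total weight is $O(kL)$.
Lemma~\ref{lem:sweep} with $a=\beta/30$ and $b=\beta/10$ gives a threshold
$\theta$ with $\leak(Y_\theta)=O(\gamma^2kL)$. Let $\XX_\theta$ be the set of
the bins not in $Y_\theta$. By~\eqref{eq:price1}, every spare arc of
$\XX_\theta$ has value greater than $5$, and every spare arc of $Y_\theta$ has
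value less than $100$. Since the search has stopped, all bins of $\XX_\theta$
are finished.

The rows of $\Gamma(\XX_\theta)$ send $\leak(Y_\theta)$ into $Y_\theta$ and
the rest of their value into $\XX_\theta$. Therefore
$L\cdot s(\XX_\theta)=\spare(\XX_\theta)-\leak(Y_\theta)$. For any set $Y$ of
bins, comparing the spare arcs one by one gives
\begin{equation}\label{eq:anyY}
\begin{split}
 L\cdot s(\XX)~\ge~F(\XX_\theta)
 &~=~\spare(\XX_\theta)-w(\XX_\theta)-\leak(Y_\theta)\\
 &~\ge~\spare(Y)-100\,w(Y)-O(\gamma^2kL).
\end{split}
\end{equation}

Suppose that all bins of $Y$ are contained in a set $W$ of nodes. Each spare
arc of $Y$ was created by a task of these bins or together with one of their
nodes. The number of nodes, the number of claim tasks, and the number of scan
tasks are each at most $\size(W)$. The number of idle tasks is at most
$\size(W)+2mL/B$. So
\begin{equation}\label{eq:weight}
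  w(Y)~\le~4\size(W)+2mL/B.
\end{equation}

First, let $Y$ consist of all bins. Then $w(Y)\le10m$. There have been fewer
than $\gamma k$ gains and $O(\sqrt\gamma\,k)$ discarded nodes, so
$\spare(Y)\ge L(k-O(\sqrt\gamma\,k))$. As $\sqrt\gamma=o(\eta)$,
inequality~\eqref{eq:anyY} gives~\eqref{eq:all}.

Second, let $\YY$ be a Tutte family, let $W$ be the union of its members, and
let $Y$ consist of the bins contained in $W$. Dividing the link values by $L$
gives a fractional matching that covers all rows. Hence there is a random
assignment that leaves each bin $d$ unassigned with probability
$\spare(\{d\})/L$. Extend it to a matching of $H$, choosing the exposed node
of each unassigned bin outside $W$ whenever this is possible. Every exposed
node in $W$ is then discarded or lies in a bin of $Y$. Since every matching
exposes at least $s(\YY)$ nodes of $W$, taking expectations gives
\[
  \spare(Y)/L~\ge~s(\YY)-O(\sqrt\gamma\,k).
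\]
Together with~\eqref{eq:anyY} and~\eqref{eq:weight}, this
gives~\eqref{eq:compete}.
\end{proof}

Lemmas~\ref{lem:time}, \ref{lem:balanced}, and~\ref{lem:compete} prove
Proposition~\ref{prop:local}. This completes the proof of
Theorem~\ref{thm:main}.

\section{Applications}
\label{sec:apps}

For positive lengths, a shortest $T$-join is a forest. In linear time, we can
split it into $|T|/2$ edge-disjoint paths that pair up the terminals.
Conversely, the symmetric difference of shortest paths between the pairs of
any perfect matching of $T$ is a $T$-join. Thus Theorem~\ref{thm:main} also
computes a minimum-length matching. A disconnected graph is handled component
by component, provided that each component has an even number of terminals.

\subsection{Geometric intersection graphs}

A family $\UU$ of objects has \DEF{density} at most $\rho$ if every set $X$
meets at most $\rho$ objects of $\UU$ whose diameter is at least that of $X$.
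We make the same assumptions on the objects as Bonnet, Cabello, and
Mulzer~\cite{BCM20}, namely constant description complexity and constant-time
primitives. Some dense intersection graphs can be handled without listing
their edges.

\begin{lemma}\label{lem:cliques}
Suppose we are given cliques of total size $\sigma$ that cover the edges of an
unweighted graph with $n$ vertices. Then a minimum-length matching of any
terminal set can be found in $(n+\sigma)^{1+o(1)}$ expected time.
\end{lemma}

\begin{proof}
Replace the edges by one new vertex for each clique, adjacent to the vertices
of the clique. This doubles every distance between original vertices, and we
apply Theorem~\ref{thm:main}.
\end{proof}

\begin{theorem}\label{thm:geo}
Let $\UU$ be a family of $n$ objects, and let $T\subseteq\UU$ contain an even
number of objects from each component of the intersection graph. A
minimum-length matching of $T$ can be found in expected time
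\begin{itemize}
\item[(i)] $(\rho n)^{1+o(1)}$, if $\UU$ consists of objects in the plane and
has density $\rho$;
\item[(ii)] $n^{1+o(1)}$, if $\UU$ consists of axis-parallel unit cubes in
$\RR^d$, for constant $d$;
\item[(iii)] $n^{4/3+o(1)}$, if $\UU$ consists of unit disks in the plane.
\end{itemize}
\end{theorem}

\begin{proof}
In case~(i), the intersection graph has $O(\rho n)$ edges and can be built in
$O(\rho n\log n)$ time~\cite[Lemma~1]{BCM20}.

In the other cases, take a grid whose cells are small enough that objects with
centers in one cell intersect. Each cell interacts with $O(1)$ other cells.
For each such pair, we cover the edges between the two cells by complete
bipartite graphs. Both sides of such a graph are cliques, so their union is a
clique. For cubes, range trees~\cite{BCKO08} give covers of total size
$O(n\log^dn)$. For disks, the algorithm of Katz and Sharir~\cite{KS97} gives
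total size $O(n^{4/3}\log n)$. The construction times satisfy the same bounds,
and Lemma~\ref{lem:cliques} applies.
\end{proof}

\subsection{Points in a grid}

The $L_1$-distance between points of $\{1,\dots,\Delta\}^d$ is their distance
in the grid graph. This gives the following bound, which is almost linear for
point sets that occupy a constant fraction of the grid.

\begin{corollary}\label{cor:grid}
Let $d$ be a constant. Given a subset of $\{1,\dots,\Delta\}^d$ of even size,
we can find a perfect matching of minimum total $L_1$-length in
$\Delta^{d+o(1)}$ expected time.
\end{corollary}

Minimum-weight decoding of a surface code~\cite{DKLP02} is the shortest
$T$-join problem in a grid-like graph, where the boundary is represented by
one additional vertex. For bounded integer weights, Theorem~\ref{thm:main}
solves it in almost-linear expected time for every syndrome. This includes the
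three-dimensional graphs that arise from repeated measurements.

\subsection{Planar cuts and postman tours}

The cuts of a connected plane graph are the $\emptyset$-joins of its dual.
Negating the weights and applying Theorem~\ref{thm:main} to the dual yields
the next result. For weights $\pm1$, it computes a ground state of a planar
$\pm J$ spin glass without external field.

\begin{corollary}\label{cor:cut}
In a simple planar graph with $n$ vertices and integer edge weights of
absolute value at most $W\ge1$, a maximum cut can be found in
$(nW)^{1+o(1)}$ expected time.
\end{corollary}

Let $T$ be the set of vertices of odd degree. Doubling the edges of a shortest
$T$-join and taking an Euler tour gives an optimal postman tour~\cite{EJ73}.

\begin{corollary}\label{cor:post}
In a connected unweighted graph with $m$ edges, a shortest closed walk that
traverses every edge can be found in $m^{1+o(1)}$ expected time.
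\end{corollary}

\section{Conclusion}

We have shown that shortest $T$-joins, and with them minimum-length matchings
in graph metrics, can be computed in time almost linear in the total edge
length. Our argument depends on the fact that a growing moat uses up the edges
around it. Across long edges, many moats can move for a long time without
gaining volume, and Lemma~\ref{lem:total} says nothing about such motion. For
this reason we do not obtain a running time of $m^{1+o(1)}\log W$ for lengths
up to $W$. That question remains open, as does an almost-linear exact
algorithm for Euclidean matching. For unit disk graphs, it may be possible to
avoid the clique cover, and with it the exponent $4/3$, by maintaining the
moats in geometric data structures. Finally, Lemma~\ref{lem:walk} is our only
use of randomness, and it would be interesting to replace it.

\begin{thebibliography}{99}

\bibitem{Bar82} F.~Barahona. On the computational complexity of Ising spin
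glass models. \emph{J. Phys. A} 15, 1982.

\bibitem{Bar90} F.~Barahona. Planar multicommodity flows, max cut, and the
Chinese postman problem. In \emph{Polyhedral Combinatorics}, DIMACS Series~1,
1990.

\bibitem{Baz26} L.~Bazzi. Improved decoding algorithms for surface codes under
independent bit-flip and phase-flip errors. arXiv:2601.00972, 2026.

\bibitem{BCKO08} M.~de Berg, O.~Cheong, M.~van Kreveld, and M.~Overmars.
\emph{Computational Geometry: Algorithms and Applications}. Springer, 3rd
edition, 2008.

\bibitem{BCM20} \'E.~Bonnet, S.~Cabello, and W.~Mulzer. Maximum matchings in
geometric intersection graphs. In \emph{Proc. STACS}, 2020. arXiv:1910.02123.

\bibitem{BCK23} J.~van den Brand, L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng,
M.~Probst Gutenberg, S.~Sachdeva, and A.~Sidford. A deterministic
almost-linear time algorithm for minimum-cost flow. In \emph{Proc. FOCS},
2023.

\bibitem{CHI17} S.~Chechik, T.~D. Hansen, G.~F. Italiano, V.~Loitzenbauer, and
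N.~Parotsidis. Faster algorithms for computing maximal 2-connected subgraphs
in sparse directed graphs. In \emph{Proc. SODA}, 2017.

\bibitem{CKL24} L.~Chen, R.~Kyng, Y.~P. Liu, S.~Meierhans, and M.~Probst
Gutenberg. Almost-linear time algorithms for incremental graphs: cycle
detection, SCCs, $s$-$t$ shortest path, and minimum-cost flow. In
\emph{Proc. STOC}, 2024. arXiv:2311.18295.

\bibitem{CKL22} L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and
S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. In
\emph{Proc. FOCS}, 2022.

\bibitem{DKLP02} E.~Dennis, A.~Kitaev, A.~Landahl, and J.~Preskill.
Topological quantum memory. \emph{J. Math. Phys.} 43, 2002.

\bibitem{DPS18} R.~Duan, S.~Pettie, and H.-H. Su. Scaling algorithms for
weighted matching in general graphs. \emph{ACM Trans. Algorithms} 14, 2018.

\bibitem{EJ73} J.~Edmonds and E.~L. Johnson. Matching, Euler tours and the
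Chinese postman. \emph{Math. Program.} 5, 1973.

\bibitem{GT91} H.~N. Gabow and R.~E. Tarjan. Faster scaling algorithms for
general graph-matching problems. \emph{J. ACM} 38, 1991.

\bibitem{GKK13} A.~Goel, M.~Kapralov, and S.~Khanna. Perfect matchings in
$O(n\log n)$ time in regular bipartite graphs. \emph{SIAM J. Comput.} 42,
2013.

\bibitem{Had75} F.~Hadlock. Finding a maximum cut of a planar graph in
polynomial time. \emph{SIAM J. Comput.} 4, 1975.

\bibitem{HG25} O.~Higgott and C.~Gidney. Sparse Blossom: correcting a million
errors per core second with minimum-weight matching. \emph{Quantum} 9, 2025.

\bibitem{KS97} M.~J. Katz and M.~Sharir. An expander-based approach to
geometric optimization. \emph{SIAM J. Comput.} 26, 1997.

\bibitem{LLZ26} G.~Z. Li, J.~Li, and J.~Zhang. Maximum cardinality matching in
$n^{2+o(1)}$ time. arXiv:2610.40591, 2026.

\bibitem{LT80} R.~J. Lipton and R.~E. Tarjan. Applications of a planar
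separator theorem. \emph{SIAM J. Comput.} 9, 1980.

\bibitem{MV80} S.~Micali and V.~V. Vazirani. An $O(\sqrt{|V|}\,|E|)$ algorithm
for finding maximum matching in general graphs. In \emph{Proc. FOCS}, 1980.

\bibitem{MS06} M.~Mucha and P.~Sankowski. Maximum matchings in planar graphs
via Gaussian elimination. \emph{Algorithmica} 45, 2006.

\bibitem{OAI26} OpenAI. Almost-linear-time maximum-cardinality matching in
general graphs. Preprint, \url{https://github.com/openai/math}, 2026.

\bibitem{Pet12} S.~Pettie. A simple reduction from maximum weight matching to
maximum cardinality matching. \emph{Inform. Process. Lett.} 112, 2012.

\bibitem{Seb90} A.~Seb\H{o}. Undirected distances and the postman-structure of
graphs. \emph{J. Combin. Theory Ser. B} 49, 1990.

\bibitem{Sey81} P.~D. Seymour. On odd cuts and plane multicommodity flows.
\emph{Proc. London Math. Soc.} 42, 1981.

\bibitem{SWK90} W.-K. Shih, S.~Wu, and Y.~S. Kuo. Unifying maximum cut and
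minimum cut of a planar graph. \emph{IEEE Trans. Comput.} 39, 1990.

\end{thebibliography}

\end{document}
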